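# Pointwise Source Polarization and Cube-Root Redundancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pointwise form of source polarization is studied, in which the high-entropy indices may depend on the realization. For a memoryless source with side information and any $\epsilon>0$, a linear transform of $N$ samples is constructed that leaves only $N^{1/3+\epsilon}$ bits unpolarized and has a quasi-polynomial-time successive decoder. Fixed index sets cannot in general bring this exponent below $1/2$. The main application is lossy compression of every sequence over a finite alphabet to within $N^{1/3+\epsilon}$ bits of the rate-distortion bound. A lossless scheme with feedback is obtained as well.

## I. Introduction

Source polarization [1] turns $N$ samples of a memoryless source into bits of which nearly all are either fair or determined by their predecessors. The number of exceptions governs the redundancy of the resulting codes. Polar codes for lossy compression were introduced in [2] and given finite-length bounds in [3]. Large kernels, used for channel coding in [4], reduce their redundancy to $N^{1/2+\epsilon}$ bits [5].

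For channel coding the exponent $1/2$ is in general optimal. For lossy coding it is not, since exhaustive search in an unstructured codebook has redundancy $O(\log N)$ [6]. We know of no published scheme for general sources that goes below $\sqrt N$ in polynomial or quasi-polynomial time.

Here we lower the exponent to $1/3+\epsilon$, which takes the scaling exponent of lossy compression from about $2$ to about $3/2$. For every $a>0$, encoding time $N^{O(\log^a N)}$ suffices for redundancy
$$N^{\frac{2+a}{4+3a}+o(1)},$$
and decoding takes polynomial time. With a polynomial-time encoder we obtain only $N^{1/2-1/\log\log N}$. We do not reach logarithmic redundancy. The construction is randomized and its constants are large.

Logarithms are to base 2. A *fair* bit is uniform on $\mathbb F_2$, and $\langle\cdot,\cdot\rangle$ is the inner product mod 2. The *distance* between two laws is their total variation distance. Running times allow coin tosses with rational bias.

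## II. Pointwise polarization of memoryless sources with side information

Let $(X^N,Y^N)$ consist of $N$ independent drawings from $(X,Y)$, where $X\in\mathbb F_2^b$ and $Y$ ranges over a countable set. Any finite alphabet for $X$ can be embedded in some $\mathbb F_2^b$. Put
$$\imath=-\log P(X^N\mid Y^N).$$
For statements about complexity, we assume that $(X,Y)$ can be sampled in time $N^{O(1)}$. We also assume that the probability of each bit of $X$, given $Y$ and the earlier bits, is a rational number computable in that time.

**Definition 1.** A *polarizer* of length $N$ and depth $T$ has three parts.

1. A random code $C$, independent of the source, specifies binary matrices $G_0,\dots,G_T$. The vectors $U_t=X^NG_t$ are called *rows*.
2. A *predictor* computes from $(C,Y^N,U_0,\dots,U_{t-1})$ a product distribution $Q_t$ for $U_t$. Under $Q_0$ all bits are fair. For $t\ge1$, the predictor designates one bit of each nonempty row as the *pivot*. Under $Q_t$, the bits before the pivot are constant and the bits after it are fair.
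3. An estimate $\hat x(C,Y^N,U_0,\dots,U_T)$ of $X^N$ is given.

Besides its true law, the tuple $(C,Y^N,X^N,U_0,\dots,U_T)$ has a *model law*. This is obtained by drawing $(C,Y^N)$, then drawing each $U_t$ from $Q_t$, and finally setting $X^N=\hat x$. The *error* of the polarizer is the distance between the two laws.

We call the bits of $U_0$ and the bits after the pivots *free*. Only the pivots, at most $T$ in number, are unpolarized. Their positions may vary with the realization.

**Theorem 1.** *There is an absolute constant $c$ with the following property. Let $N\ge16$ and $b\le N$, let $\lambda,k$ be integers with $\log N\le\lambda\le k\le N$, and put $J=4\lceil c\sqrt{k\lambda}\rceil$. Then there is a polarizer of length $N$ with error $O(N^72^{-\lambda})$ and depth*
$$T\le 2bkJ^2N^{\gamma},\qquad \gamma=\frac{\log(4J)}{\log(kJ)}.$$
*Its code has size $N^{O(1)}$. The code can be sampled, and the predictor and $\hat x$ evaluated, in time $2^{O(k)}$.*

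**Corollary 1.** *Let $b=O(\log N)$ and fix $A>0$. For large $N$ there is a polarizer with error at most $N^{-A}$ and $T\log^2N\le\rho$, in either of the following cases:*

- *(i) $\rho=N^{(2+a)/(4+3a)+o(1)}$, with running time $N^{O(\log^aN)}$, for any fixed $a>0$;*
- *(ii) $\rho=N^{1/2-1/\log\log N}$, with running time $N^{O(1)}$.*

*Proof.* Take $\lambda=\lceil(A+8)\log N\rceil$. For (i), take $k=\lceil\lambda^{1+a}\rceil$, so that $J=\Theta(\lambda^{1+a/2})$. For (ii), take $k$ to be a constant multiple of $\lambda$, large enough that $k\ge2^{12}J$. Then
$$\gamma=\frac12-\frac{\log(k/(16J))}{2\log(kJ)}\le\frac12-\frac{2-o(1)}{\log\log N}.\qquad\blacksquare$$

The free bits account for almost exactly the information in each realization.

**Proposition 1.** *Consider a polarizer with error $\varepsilon$ whose rows $U_1,\dots,U_T$ have length at most $w$, where $w\ge1$. Let $F$ be the number of free bits and $F'$ the rank of the corresponding linear forms. Under the true law, except with probability $3\varepsilon+(Nb+1)2^{-\lambda}$, all constant predictions are correct, $\hat x=X^N$, and*
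$$\imath-T\log(2w)-\lambda\le F'\le F\le\imath+1. \tag{1}$$

*Proof.* Call a sequence $x^N$ *recovered* if all constant predictions are correct and $\hat x=x^N$. This always holds under the model law, so it fails with true probability at most $\varepsilon$.

Given $(C,Y^N)$, a realization has true mass $2^{-\imath}$ and model mass at most $2^{-F}$. The model mass is less than half the true mass with true probability at most $2\varepsilon$. This gives the last inequality in (1).

Given $(C,Y^N)$, a recovered sequence is determined by the pivot positions, the pivot values, and the values of a basis of the free forms. Hence at most $(2w)^T2^r$ recovered sequences have $F'=r$. Those among them with $\imath>r+T\log(2w)+\lambda$ have total probability at most $2^{-\lambda}$. Sum over $0\le r\le Nb$. ∎

Suppose that $-\log P(X|Y)$ has positive finite variance and that $F$ depends only on $C$, as it does for a fixed high-entropy set. Then (1) and the central limit theorem force $T=\Omega(\sqrt N/\log N)$. Theorem 1 therefore depends on letting the pivots move.

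The rest of this section constructs the polarizer. Write $\delta=2^{-\lambda}$ and $m=kJ$. The *softness* of a $\mathrm{Ber}(p)$ bit is
$$\phi=\min\{p,\ 1-p,\ (1-2p)^2\}^{3/4}.$$
It vanishes for fair bits and for constant bits.

We need two tools. The first says that revealing random parities one at a time produces only a bounded amount of softness, whatever the prior.

**Proposition 2.** *Let $V$ have any distribution $\mu_0$ on $\mathbb F_2^M$. Let $g_1,g_2,\dots$ be uniform vectors, independent of each other and of $V$, and let $\mu_r$ be the posterior of $V$ given the first $r$ pairs $(g_i,\langle g_i,V\rangle)$. Under $\mu_{r-1}$ and given $g_r$, let $\phi_r$ be the softness of the $r$th parity and $2^{-\ell_r}$ the probability of its observed value. Let $\chi_r$ be the indicator of $\sum_v\mu_r(v)^{3/2}<1/2$. Then*
$$\mathbb E\sum_{r\ge1}\Big[\phi_r+\cosh\frac{\ell_r-\chi_{r-1}}4-1+|\chi_r-\chi_{r-1}|\Big]$$
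*is bounded by an absolute constant.*

The second says that the cost of inference is exponential only in the total softness. Its proof adapts the sparse amplitude expansions used to simulate quantum circuits [7].

**Proposition 3.** *Let $M=N^{O(1)}$, and let $\Phi=O(k)$ be an integer. In time $2^{O(k)}$, a product distribution $P$ on $\mathbb F_2^M$ with rational parameters of polynomial length can be converted into a distribution $\tilde P$ with two properties. The $\tilde P$-probability of any affine subspace is exactly computable in time $2^{O(k)}$. If the bits of $P$ have total softness at most $\Phi$, then $\tilde P$ is within distance $3\delta$ of $P$.*

The basic transformation merges $m$ independent copies of a polarizer of depth $T$ whose row lengths are nonrandom. It combines incremental binning [8] with a staggered schedule. Staggering was used for a different purpose in [9].

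*Transform:* Give copy $i$ a delay $h_i\in\{0,\dots,J-1\}$, using each delay $k$ times. For $1\le s\le S=T+J-1$, let $V_s\in\mathbb F_2^{M_s}$ be the concatenation of the rows $U^{(i)}_{s-h_i}$ with $1\le s-h_i\le T$. The predictors of the copies assign to $V_s$ a product distribution $P_s$, which depends on $V_1,\dots,V_{s-1}$. Put $K_s=-\log P_s(V_s)$ and $K_0=0$.

To choose *offsets*, run the model laws of $m$ fresh copies once, obtaining values $K_s^*$. Set
$$n_s=\min\{\lfloor K_s^*\rfloor,\ M_s+\lambda\},\qquad n_0=0.$$
The offsets are then held fixed.

The new code consists of the codes of the copies together with independent uniform vectors $g_{s,r}\in\mathbb F_2^{M_s}$. The parities $Z_{s,r}=\langle g_{s,r},V_s\rangle$, $r\ge1$, form *column* $s$. Put
$$r_s(t)=n_s+t-sJ.$$
The new row $0$ consists of the rows $U_0^{(i)}$ and all $Z_{s,r}$ with $1\le r\le r_s(0)$. For $1\le t\le 2SJ$, the new row $t$ lists the bits $Z_{s,r_s(t)}$ with $r_s(t)\ge1$, in increasing order of $s$.

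*Predictor:* The columns are decoded in order, at times $0=\tau_0<\tau_1<\dots<\tau_S$. Column $s$ is *current* during the steps $\tau_{s-1}<t\le\tau_s$.

When column $s$ becomes current, compute $P_s$ from the earlier decisions $\hat V_1,\dots,\hat V_{s-1}$ and convert it to $\tilde P_s$ by Proposition 3. Let $\mu$ be $\tilde P_s$ conditioned on the parities of column $s$ seen so far, and update $\mu$ after each row. If a conditioning event has probability zero, replace $\mu$ by the point mass at $0$.

While column $s$ is current, the bits of a row are predicted as follows.

| Column | Prediction |
|---|---|
| before $s$ | constant, computed from the decision for that column |
| $s$ | distributed according to $\mu$ |
| after $s$ | fair |

The bit of column $s$ is the pivot. If it is absent from the row, a bit at the boundary between the other two groups serves as the pivot. After time $\tau_S$ all bits are constant.

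Let $\tau_s$ be the first $t\in[\tau_{s-1}+J/2,\ 2sJ]$ at which $r_s(t)\ge1$ and the updated $\mu$ has an atom of mass at least $1-\delta$. That atom is $\hat V_s$. If there is no such $t$, put $\tau_s=2sJ$ and $\hat V_s=0$. Finally, $\hat x$ applies the estimates of the copies to their rows $U_0^{(i)}$ and the rows contained in $\hat V_1,\dots,\hat V_S$.

The construction exploits the slow variation of $K_s$. Apart from a deterministic trend, the information in the rows of one copy changes appreciably about once in $J$ steps. With $kJ$ copies, $K_s-K_{s-1}$ fluctuates by about $\sqrt k$, however widely $K_s$ itself is spread. A lag of $J\asymp\sqrt{k\lambda}$ steps between columns then suffices. Each merge multiplies the depth by $O(J)$ and the length by $kJ\asymp J^3/\lambda$, which is the origin of the cube root. The following condition makes this precise.

**Definition 2.** For a polarizer with nonrandom row lengths, let $\kappa_t=-\log Q_t(U_t)$ and let $\phi_t$ be the softness of the pivot. Set both to zero for empty rows and for $t\notin[1,T]$. Put $\psi(x)=\cosh(x/12)-1$. The polarizer is *$c_0$-regular* if there are nonrandom numbers $e_t$ such that, under the model law,
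$$\sum_{t\in I}\mathbb E\big[\phi_t+\psi(\kappa_t-\kappa_{t-1}-e_t)\big]\le c_0 \tag{2}$$
for every set $I$ of $J$ consecutive integers.

**Proposition 4.** *There is an absolute integer $c_0\ge5$ for which the following hold.*

*(a) The merged polarizer is $c_0$-regular, whatever the nonnegative integer offsets and the distributions $\tilde P_s$.*

*(b) Take $c=96(c_0+1)$ and $\Phi=(2c_0+1)k$. Suppose the copies are $c_0$-regular and have error $\varepsilon$. Then, with probability at least $1-2S\delta$ over the offsets, the merged polarizer has error at most $m\varepsilon+O(S^2\delta)$.*

Propositions 2–4 are proved in the appendix.

*Proof of Theorem 1.* For length one, take depth $T_0=bJ$. Put the $i$th bit of $X$ in row $iJ$, leave the other rows empty, and predict with the true conditional probabilities. The error is zero. Since $\mathbb E\psi(\kappa_t)\le\mathbb Ee^{\kappa_t/12}\le2$, condition (2) holds with $e_t=0$ and bound $5$.

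Now merge repeatedly, using one list of offsets for all merges at a given level. The polarizer of length $m^j$ has depth
$$T_j=2J(T_{j-1}+J-1)\le4JT_{j-1}\le bJ(4J)^j.$$
For general $N$, write $N$ in base $m$. Run the corresponding polarizers one after another, pooling their rows $0$. With $L=\lfloor\log N/\log m\rfloor$, the depth is at most
$$m\sum_{j\le L}T_j\le2bkJ^2(4J)^L\le2bkJ^2N^\gamma.$$

There are at most $N$ merges, and each has $S=O(N^3)$. We include the random offsets in $C$. By Proposition 4, the total error, counting the probability of bad offsets, is $O(N^7\delta)$.

The code has polynomial size. The predictor makes polynomially many evaluations of the kind in Proposition 3. In particular, it tests for an atom by computing the coordinatewise majority under $\mu$ and then its mass. Choosing the offsets takes one simulation per level. As $k\ge\log N$, the total time is $2^{O(k)}$. ∎

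In the remaining sections the alphabets are fixed and finite, $A$ is an arbitrary constant, and $N$ is large. The redundancy $\rho$ and the *allowed time* are those of either case of Corollary 1. Any overhead of $O(T\log N)$ bits is $o(\rho)$.

## III. Lossless source coding

An encoder observes $X^N$, a decoder observes $Y^N$, and they share a two-way noiseless link. Fix a polarizer whose code is known to both.

*Encoding:* Send $U_0$. In round $t$, receive the pivot position from the decoder, and send the pivot bit and the bits after it.

*Decoding:* In round $t$, compute $Q_t$, announce the pivot position, and fill in the constant bits. At the end, output $\hat x$.

*Performance:* The two directions together carry $F+O(T\log N)$ bits. Proposition 1 gives the following.

**Theorem 2.** *With probability at least $1-N^{-A}$, the decoder recovers $X^N$ and the total communication is at most $-\log P(X^N|Y^N)+\rho$ bits.*

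*Complexity:* The encoder takes polynomial time and the decoder takes the allowed time.

The communication is always $N^{O(1)}$, so its mean is $NH(X|Y)+O(\rho)$. In the Slepian–Wolf setting with feedback, one applies the scheme first to $Y^N$ and then to $X^N$ given $Y^N$. Dividing the block between the two orders attains every point of the rate region, in mean rate, to within $O(\rho/N)$. Interactive schemes based on unstructured binning are studied in [8] and [10].

## IV. Application to lossy source coding: Duality

Now let $Y$ be the source and $X$ its reproduction under a test channel. The joint law $P_{XY}$ is either fixed with rational entries or a joint type of length $N$. As in [2], we fix the high-entropy bits in advance and sample the others. The use of polar codes to simulate a test channel in this way is developed in [11].

To allow a nonuniform reproduction we use Gallager's mapping [12]. Take $b=\lceil3\log N\rceil$. Choose a map $\Gamma$ from $\mathbb F_2^b$ onto the support of $X$ such that
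$$2^{-b}|\Gamma^{-1}(x)|\ge(1-N^{-2})P_X(x).$$
This is possible because every nonzero $P_X(x)$ is at least $1/N$. Given $(X,Y)$, let $X'$ be uniform on $\Gamma^{-1}(X)$. Fix a polarizer for $(X',Y)$. The terminals share its code and an independent fair bit for every position of every row.

*Encoding:* Given $Y^N$, generate the rows under the model law. Use the shared bits at the free positions and private coins at the pivots. Compute $\hat x$, and report failure if $\hat xG_t\ne U_t$ for some $t$. Otherwise $\hat x$ lies in the affine space, of dimension $Nb-F'$, on which the free forms equal their shared values. Send the pivot positions and the coordinates of $\hat x$ in this space.

*Decoding:* Identify the free forms from the pivot positions. Recover $\hat x$ by Gaussian elimination and apply $\Gamma$ to each symbol.

**Theorem 3.** *The source and the decoder's output $X^N$ have a joint law within distance $N^{-A}$ of $P_{XY}^{\otimes N}$. With probability at least $1-N^{-A}$, the message has length at most*
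$$\sum_{i=1}^N\log\frac{P_{X|Y}(X_i|Y_i)}{P_X(X_i)}+o(\rho).$$
*The encoder takes the allowed time and the decoder takes polynomial time.*

*Proof.* Whether a position is free depends only on $C$, $Y^N$ and the earlier rows. The encoder therefore generates exactly the model law. Under the true law, Proposition 1 shows that, outside an event of polynomially small probability, the encoder's check succeeds and
$$Nb-F'\le Nb+\log P(X'^N|Y^N)+O(T\log N).$$
By the choice of $\Gamma$,
$$Nb+\log P(X'^N|Y^N)\le\sum_i\log\frac{P_{X|Y}(X_i|Y_i)}{P_X(X_i)}+1.$$
The pivot positions cost $O(T\log N)$ bits. Passing to the model law changes probabilities by at most the error of the polarizer, which we choose to be a small enough negative power of $N$. ∎

## V. Covering individual sequences

The type covering lemma [13] says that about $2^{NI(\pi)}$ words suffice to give every sequence of type $\pi_Y$ a partner of joint type $\pi$. Here $I(\pi)$ is the mutual information of $\pi$. We give an algorithmic version, which needs neither shared randomness nor a source model.

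**Theorem 4.** *There is a deterministic encoder and decoder, described by $N^{O(1)}$ bits, with the following property. For every joint type $\pi$ and every $y^N$ of type $\pi_Y$, the encoder sends at most $NI(\pi)+o(\rho)$ bits, and the decoder outputs a sequence having joint type $\pi$ with $y^N$. The encoder takes the allowed time and the decoder takes polynomial time. Such a pair can be sampled in the allowed time, with success probability $1-o(1)$.*

*Proof.* Apply Theorem 3 with $P_{XY}=\pi$ and $A>|\mathcal X||\mathcal Y|$. Implement each private coin with $N$ fair bits, which changes probabilities by at most $T2^{-N}$.

A *trial* consists of a code, its shared bits, the private bits, and a uniform permutation of the coordinates. It succeeds on $y^N$ if the scheme, run on the permuted sequence, produces joint type $\pi$ within the stated length.

Under $\pi^{\otimes N}$, the joint type equals $\pi$ with probability at least $2p$, where $p=\frac12(N+1)^{-|\mathcal X||\mathcal Y|}$ [13]. On this event the sum in Theorem 3 equals $NI(\pi)$. Also, $Y^N$ is uniform on its type class once its type is given. Hence a trial succeeds on any fixed $y^N$ of type $\pi_Y$ with probability at least $p$.

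Draw $\lceil N^2/p\rceil$ independent trials for each $\pi$. All of them fail on a given $y^N$ with probability at most $e^{-N^2}$, and there are only $2^{O(N)}$ pairs $(\pi,y^N)$. So with probability $1-o(1)$ every pair has a successful trial. The encoder finds one by trying them all. It sends $\pi$, the index of the trial, and the trial's message. The first two cost $O(\log N)$ bits. ∎

Let $d(y,x)\ge0$ be a rational distortion measure such that each $y$ has a reproduction of distortion zero. Let $R(P,D)$ be its rate-distortion function, and write $P_{y^N}$ for the type of $y^N$.

**Corollary 2.** *For rational $D\ge0$, and with the complexity of Theorem 4, every $y^N$ can be reproduced with total distortion at most $ND$ from at most*
$$NR(P_{y^N},D)+\rho$$
*bits.*

*Proof.* Take an optimal test channel for $P_{y^N}$. Round its joint counts down, and assign the remaining occurrences of each source letter to a reproduction of distortion zero. The distortion does not increase. The joint law changes by $O(1/N)$, so the mutual information changes by $O(\log N/N)$. The encoder finds a joint type this good by enumeration and applies Theorem 4. ∎

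For example, let $D<1/2$ and let $\mathcal H$ be the binary entropy function. We obtain binary codes of covering radius at most $DN$ and size at most
$$2^{N(1-\mathcal H(D))+N^{1/3+\epsilon}},$$
in which a covering codeword for any given word is found in quasi-polynomial time.

Suppose next that the source is memoryless with a law $P$ of full support, and that $R(\cdot,D)$ is twice continuously differentiable near $P$. Taylor expansion gives $\mathbb E R(P_{Y^N},D)=R(P,D)+O(1/N)$. The mean rate therefore exceeds $R(P,D)$ by $O(\rho/N)$, which is $O(N^{-2/3+\epsilon})$ in case (i) with $a$ large.

Two questions remain open here: whether the exponent $1/3$ can be reached in polynomial time, and whether it can be lowered in quasi-polynomial time.

## VI. Appendix

### A. Proof of Proposition 2

Condition on the current posterior $\mu$. Put $\Psi=\sum_v\mu(v)^{3/2}$, and let $\Psi'$ be its value after the next parity. The quantity $p_g(v)=\mu\{v':\langle g,v'\rangle=\langle g,v\rangle\}$ has mean $(1+\mu(v))/2$ over $g$. By Jensen's inequality,
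$$\mathbb E\Psi'=\sum_v\mu(v)^{3/2}\,\mathbb E\,p_g(v)^{-1/2}\ge\sum_v\mu(v)^{3/2}\Big(1+\frac{1-\mu(v)}4\Big).$$
Since $1-\mu(v)\ge1-\Psi^{2/3}\ge\frac23(1-\Psi)$, we obtain
$$\mathbb E(1-\Psi')\le(1-\Psi)(1-\Psi/6). \tag{3}$$
Consequently,
$$\mathbb E\sqrt{1-\Psi'}\le\sqrt{1-\Psi}-\tfrac1{12}\Psi\sqrt{1-\Psi}.$$
By telescoping, the expected sum of $\Psi\sqrt{1-\Psi}$ over all steps is at most $12$. It remains to bound the conditional mean of each summand in the proposition by $O(\Psi)$ when $\Psi<1/2$, and by $O(\sqrt{1-\Psi})$ otherwise.

Let $q$ be the smaller of the two probabilities of the next parity, and put $\beta=1-2q$. Parseval's identity gives $\mathbb E\beta^2=\sum_v\mu(v)^2$. By the Cauchy–Schwarz inequality and the monotonicity of norms,
$$\Psi^2\le\mathbb E\beta^2\le\Psi^{4/3}\le\Psi. \tag{4}$$
We also use the fact that an outcome of probability $p=2^{-\ell}$ satisfies $pe^{\ell/4}\le\sqrt p$.

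*Case $\Psi<1/2$.* By (4), $\mathbb E\phi\le(\mathbb E\beta^2)^{3/4}\le\Psi$.

Given $g$, the mean of $\cosh((\ell-1)/4)-1$ is $O(\beta^2)$. Indeed, $|\ell-1|\le2\beta$ when $\beta\le1/2$, and the mean is $O(1)$ for every $\beta$. Averaging over $g$ gives $O(\Psi)$.

If $\beta\le1/2$, then $\Psi'\le8\Psi$. So for $\Psi<1/16$, a change of $\chi$ requires $\beta>1/2$, which has probability at most $4\Psi$. For $\Psi\ge1/16$ the bound $16\Psi$ is trivial.

*Case $\Psi\ge1/2$.* By (4), $\mathbb Eq\le(1-\mathbb E\beta^2)/2\le1-\Psi$. We have $\phi\le\sqrt q$.

Given $g$, the mean of $\cosh(\ell/4)-1$ is $O(\sqrt q)$, because the rarer outcome contributes at most $\sqrt q$ and the other has $\ell\le2q$. Both terms therefore have mean $O(\sqrt{1-\Psi})$.

Finally, (3) and Markov's inequality show that $\chi$ changes with probability at most $2(1-\Psi)$. ∎

### B. Proof of Proposition 3

For bit $i$, let $q_i$ be its smaller probability and put $\beta_i=1-2q_i$. Choose an orthonormal basis $f_i^0,f_i^1$ of the real functions on $\mathbb F_2$ as follows. If $q_i\le\beta_i^2$, take the two point indicators, with $f_i^0$ at the likelier value. Otherwise take $f_i^0=(1,1)/\sqrt2$ and $f_i^1=\pm(1,-1)/\sqrt2$, with $f_i^1$ positive at the likelier value.

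The square root of the law of bit $i$ is proportional to $f_i^0+\alpha_if_i^1$, where $0\le\alpha_i\le1$. In the first case $\alpha_i^2\le2q_i$, and in the second $\alpha_i\le\beta_i$. Thus $\alpha_i^{3/2}\le2\phi_i$.

If $u,u'$ are unit vectors, the distributions $u^2$ and $u'^2$ are within distance $\|u-u'\|_2$. We may therefore round each $\alpha_i$ down to a multiple of $\delta/M$, at a total cost of $\delta$. This also keeps the lengths of the rational numbers from growing between levels.

For $B\subseteq\{1,\dots,M\}$, put $\alpha_B=\prod_{i\in B}\alpha_i$. Let $f_B$ be the tensor product with factor $f_i^1$ for $i\in B$ and $f_i^0$ elsewhere. The rounded law is proportional to $\xi^2$, where $\xi=\sum_B\alpha_Bf_B$ and $\|\xi\|_2\ge1$. If the total softness is at most $\Phi$, then
$$\sum_B\alpha_B^{3/2}=\prod_i(1+\alpha_i^{3/2})\le2^{3\Phi}.$$

Let $\tilde\xi$ retain the terms with $\alpha_B\ge\eta$, where $\eta=\delta^42^{-6\Phi}$. There are at most $\eta^{-3/2}2^{3\Phi}=2^{O(k)}$ such terms, and
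$$\|\xi-\tilde\xi\|_2^2\le\eta^{1/2}2^{3\Phi}=\delta^2.$$
Hence $\tilde P=\tilde\xi^2/\|\tilde\xi\|_2^2$ is within distance $3\delta$ of $P$.

The retained sets are closed under taking subsets, so they can be listed by adding one element at a time. If the list exceeds the stated bound, we stop and return the point mass at $0$.

Each product $f_Bf_{B'}$ is a rational constant times a character times the indicator of an affine subspace. Its sum over any affine subspace can be computed by Gaussian elimination. Summing over the pairs $B,B'$ gives the required probabilities. ∎

### C. Proof of Proposition 4(a)

We work under the model law of the merged polarizer. Call step $t$ *live* if the current column appears in row $t$. The live steps of a column form a nonempty interval, which we call its *run*. Expose each vector $g_{s,r}$ together with its parity. At a live step, $\mu$ is determined by the past, the new vector is uniform, and the parity is drawn according to $\mu$. Each run is therefore a stopped copy of the process in Proposition 2.

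At a live step, let $2^{-\ell_t}$ be the probability of the pivot's value, and let $\chi_t$ be the indicator of Proposition 2 for the posterior *before* that step. At other steps put $\ell_t=\chi_t=0$. Let $\nu_t$ count the runs begun by time $t$. Let $w_t$ be the length of row $t$ for $1\le t\le2SJ$, with $w_t=0$ for $t\le0$ and $w_t=S$ for $t>2SJ$. These numbers are nonrandom.

The columns whose runs have begun all appear in the row, and its other bits are fair. Hence, for every integer $t$,
$$\kappa_t=w_t-\nu_t+\ell_t.$$
Take $e_t=w_t-w_{t-1}$. Put $x_t=|\ell_t-\chi_t|$, and let $j_t$ be the indicator of $(\chi_t,\nu_t)\ne(\chi_{t-1},\nu_{t-1})$. Then $|\kappa_t-\kappa_{t-1}-e_t|\le x_t+x_{t-1}+2j_t$, and convexity gives
$$\psi(\kappa_t-\kappa_{t-1}-e_t)\le\tfrac13\big[\psi(3x_t)+\psi(3x_{t-1})+\psi(6)j_t\big]. \tag{5}$$
Here $\psi(3x)=\cosh(x/4)-1$. Also, $j_t=1$ only if a run starts at $t$, a run ends at $t-1$, or $\chi$ changes within a run.

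Every column is current for at least $J/2$ steps. So the steps of $I$, together with the step just before $I$, meet at most three runs. Apply Proposition 2 to each of these runs, conditionally on the past, from its first step in this range. The terms are nonnegative, so stopping only decreases their sum. The ends of the runs contribute at most six further nonzero values of $j_t$. By (5), the left side of (2) is bounded by an absolute constant. ∎

### D. Proof of Proposition 4(b)

We compare three laws.

- Under $\mathcal L_1$, the copies follow their own model laws independently, and the parities are computed from the $V_s$. Thus $V_s$ has conditional law $P_s$.
- Under $\mathcal L_2$, each $V_s$ is instead drawn from $\tilde P_s$.
- The law $\mathcal L_3$ is the model law of the merged polarizer, with $V_s=\hat V_s$.

In all three, $X^N$ is given by the estimates of the copies. The true law is within distance $m\varepsilon$ of $\mathcal L_1$.

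We will use the coupling bound for laws generated in stages. Their distance is at most the sum of the expected distances between their conditional laws at each stage, with all expectations taken under one of the two laws.

*1) Concentration.* Under $\mathcal L_1$, the increment $D_s=K_s-K_{s-1}$ is a constant plus the sum of the independent variables
$$\Delta_i=\kappa^{(i)}_{s-h_i}-\kappa^{(i)}_{s-h_i-1}-e_{s-h_i}.$$
Each delay is used $k$ times, so (2) gives $\sum_i\mathbb E\psi(\Delta_i)\le c_0k$. For $|\theta|\le1/12$,
$$e^{\theta x}-1-\theta x\le2(\cosh\theta x-1)\le288\,\theta^2\psi(x).$$
Therefore $\mathbb Ee^{\theta(D_s-\mathbb ED_s)}\le e^{288\theta^2c_0k}$. Taking $\theta=\pm\frac1{12}\sqrt{\lambda/k}$ yields
$$\Pr\big(|D_s-\mathbb ED_s|>J/16\big)\le2e^{2c_0\lambda-c\lambda/48}\le\delta. \tag{6}$$

Also $\Pr(K_s>M_s+\lambda)\le\delta$. Apply both bounds to the simulation that defines the offsets. With probability at least $1-2S\delta$,
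$$|n_s-n_{s-1}-\mathbb ED_s|\le J/16+1\quad\text{for all }s. \tag{7}$$
Fix offsets satisfying (7).

*2) From $\mathcal L_1$ to $\mathcal L_2$.* Under $\mathcal L_1$, the total softness of $P_s$ is a sum of independent variables in $[0,1]$ with mean at most $c_0k$. It exceeds $\Phi$ with probability at most $e^{(e-1)c_0k-\Phi}\le\delta$. By Proposition 3, the distance $\eta_s$ between $P_s$ and $\tilde P_s$ has mean at most $4\delta$. Hence $\mathcal L_1$ and $\mathcal L_2$ are within distance $4S\delta$.

Put $\tilde K_s=-\log\tilde P_s(V_s)$ and $\tilde K_0=0$. The $P_s$-probability that $|\tilde K_s-K_s|>1$ is at most $3\eta_s$. Define the target times
$$\sigma_s=sJ+\tilde K_s-n_s+2\lambda.$$
By (6), (7) and $J/8+3\le J/4$, the inequalities
$$3J/4\le\sigma_s-\sigma_{s-1}\le5J/4\qquad(1\le s\le S) \tag{8}$$
hold except with probability $O(S\delta)$ under $\mathcal L_1$. The same is therefore true under $\mathcal L_2$.

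*3) The columns are decoded on time.* Work under $\mathcal L_2$. Define $\tau_s$ by the predictor's rule, with $\tilde P_s$ computed from $V_1,\dots,V_{s-1}$.

Given the earlier columns and $V_s=v$, put $r=\lceil\tilde K_s+2\lambda\rceil$. The other vectors that agree with $v$ in the first $r$ parities have expected $\tilde P_s$-mass at most $2^{-r}\le\delta^2\tilde P_s(v)$. By Markov's inequality, the posterior after these parities gives $v$ mass at least $1-\delta$, except with probability $\delta$.

Let $\mathcal G$ be the event that this holds for every $s$ and that (8) holds. Then $\Pr(\mathcal G^c)=O(S\delta)$.

On $\mathcal G$ we claim that $\tau_s\le\lceil\sigma_s\rceil$ and that column $s$ stops with an atom. The inequality is clear for $s=0$. If it holds for $s-1$, then (8) gives
$$\tau_{s-1}+3J/4\le\lceil\sigma_s\rceil\le2\lambda+5sJ/4\le2sJ.$$
Moreover $r_s(\lceil\sigma_s\rceil)=\lceil\tilde K_s+2\lambda\rceil\ge1$. So the stopping condition is met by time $\lceil\sigma_s\rceil$, which proves the claim. The same inequalities show that, on $\mathcal G$,
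$$r_s(\tau_{s-1})\le\lceil\tilde K_s+2\lambda\rceil-3J/4\le\tilde K_s-2\lambda. \tag{9}$$

*4) From $\mathcal L_2$ to $\mathcal L_3$.* The predictor does not inspect column $s$ before that column becomes current. Both laws can therefore be generated one column at a time, and under both, $\tilde P_s$ and $r=\max\{r_s(\tau_{s-1}),0\}$ are the same functions of the past. Stage $s$ of $\mathcal L_2$ is turned into stage $s$ of $\mathcal L_3$ by two changes.

First, replace $V_s$ by the decision $\hat V_s$, and compute the parities after time $\tau_s$ from that decision. This matters only if $\hat V_s\ne V_s$. Under $\mathcal L_2$, $\mu$ is the exact posterior, so a decision made at an atom is wrong with probability at most $\delta$. The expected cost of this change is at most $\delta+\Pr(\mathcal G^c)$.

Second, replace the first $r$ parities by independent fair bits, and keep the rule for generating the rest. This costs nothing if $r=0$. For $r\ge1$ we use the leftover hash lemma [14] in the following form. For $V\sim\tilde P$, the first $r$ random parities, jointly with their vectors, are within distance
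$$\Pr\big(-\log\tilde P(V)<r+2\lambda\big)+\delta$$
of independent fair bits. To see this, discard the atoms heavier than $2^{-r-2\lambda}$. By pairwise independence and the Cauchy–Schwarz inequality, the rest contribute at most $\frac12(2^r2^{-r-2\lambda})^{1/2}$. By (9), the expected cost of this change is also at most $\delta+\Pr(\mathcal G^c)$.

Summing over $s$ shows that $\mathcal L_2$ and $\mathcal L_3$ are within distance $O(S^2\delta)$. The triangle inequality completes the proof. ∎

## References

[1] E. Arıkan, "Source polarization," arXiv:1001.3087, 2010.

[2] S. B. Korada and R. Urbanke, "Polar codes are optimal for lossy source coding," *IEEE Trans. Inform. Theory*, vol. 56, 2010.

[3] D. Goldin and D. Burshtein, "Improved bounds on the finite length scaling of polar codes," *IEEE Trans. Inform. Theory*, vol. 60, 2014.

[4] V. Guruswami, A. Riazanov, and M. Ye, "Arıkan meets Shannon: Polar codes with near-optimal convergence to channel capacity," arXiv:1911.03858, 2019.

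[5] H.-P. Wang, *Complexity and Second Moment of the Mathematical Theory of Communication*. PhD thesis, University of Illinois Urbana-Champaign, 2021, arXiv:2107.06420.

[6] Z. Zhang, E.-H. Yang, and V. K. Wei, "The redundancy of source coding with a fidelity criterion, Part one: Known statistics," *IEEE Trans. Inform. Theory*, vol. 43, 1997.

[7] S. Bravyi and D. Gosset, "Improved classical simulation of quantum circuits dominated by Clifford gates," *Phys. Rev. Lett.*, vol. 116, 2016.

[8] S. C. Draper, "Universal incremental Slepian-Wolf coding," in *Proc. Allerton Conf.*, 2004.

[9] S. H. Hassani and R. Urbanke, "Universal polar codes," in *Proc. IEEE Int. Symp. Inform. Theory*, 2014.

[10] H. Tyagi, P. Viswanath, and S. Watanabe, "Interactive communication for data exchange," *IEEE Trans. Inform. Theory*, vol. 64, 2018.

[11] S. M. Sriramu, R. Barz, E. Polito, and A. B. Wagner, "Fast channel simulation via error-correcting codes," in *Proc. NeurIPS*, 2024.

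[12] R. G. Gallager, *Information Theory and Reliable Communication*. Wiley, 1968.

[13] I. Csiszár and J. Körner, *Information Theory: Coding Theorems for Discrete Memoryless Systems*, 2nd ed. Cambridge University Press, 2011.

[14] J. Håstad, R. Impagliazzo, L. A. Levin, and M. Luby, "A pseudorandom generator from any one-way function," *SIAM J. Comput.*, vol. 28, 1999.
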